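# Grossly determined solutions of the Boltzmann equation: the Truesdell–Muncaster conjecture near equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the nonlinear hard-sphere Boltzmann equation in $\mathbb R^3$ we construct an invariant class of nonnegative states on which the distribution function is a Lipschitz functional of the density, momentum and energy fields. Every solution near a Maxwellian converges exponentially to a solution in this class. The result is uniform in the Knudsen number $\varepsilon$ and covers the Navier–Stokes regime at any fixed Reynolds number, where the error is $e^{-ct/\varepsilon^2}$. For localized perturbations we obtain an invariant manifold with unique asymptotic phase, although there is no spectral gap. Both closures agree with the Chapman–Enskog series to all orders. We also show that no Lipschitz closure can be defined on all small moment fields.

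## 1. Introduction

### 1.1 The problem and previous results

Truesdell and Muncaster [TM] call a class of solutions *grossly determined* if the distribution function at each instant is a fixed, possibly nonlocal, functional of the density, velocity and temperature fields at that instant. On such a class the five conservation laws close exactly. They conjectured that such classes exist and that general solutions approach them as $t\to\infty$; see the accounts in [Ca, SZ].

Gorban and Karlin [GK] put the kinetic part of Hilbert's sixth problem in the same form. They ask whether there is an invariant manifold parametrized by the hydrodynamic fields, what equations hold on it, and whether other solutions relax to it.

The best previous results known to me are these.

* **Linear equations.** Carty [Ca] and Sukhtayev–Zumbrun [SZ] proved the conjecture for a scalar linear BGK model. Kogelbauer and Karlin [KK] found the exact closure of the linearized BGK equation. The spectral theory needed for the linearized Boltzmann equation is due to Ellis and Pinsky [EP]. In [SZ, §10] it is posed as an open problem to prove decay to grossly determined solutions for *any* nonlinear kinetic or relaxation system, and to compare the resulting dynamics with the Chapman–Enskog expansion.
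* **A nonlinear model.** Kogelbauer [Ko] recently constructed a forward-invariant hydrodynamic manifold for a BGK-type equation on $\mathbb R^d$ with one conservation law and a density-dependent collision rate. The density gives local coordinates on an invariant part of it. His main theorem does not assert that the manifold attracts other solutions.
* **The Boltzmann equation.** Fluid equations are known to approximate solutions with errors that are algebraically small in time [KMN], or that are $o(1)$ or a power of the Knudsen number [BU, G1, GT]. These closures are not exact.

We prove both existence and exponential attraction for the nonlinear Boltzmann equation itself.

### 1.2 Setting

Consider $\partial_tF+v\cdot\nabla_xF=\mathcal Q(F,F)$ for hard spheres, with $x,v\in\mathbb R^3$. Put $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=\mu+\sqrt\mu f$. Then
$$\partial_tf=Bf+\Gamma(f,f),\qquad B=-v\cdot\nabla_x+L,\tag{1.1}$$
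where $L$ is the linearized collision operator and $\Gamma$ is symmetric and bilinear.

Let $e_0,\dots,e_4$ be an orthonormal basis of $\ker L=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}\sqrt\mu$, and let $\Pi$ be the orthogonal projection onto $\ker L$. The *moments* $\mathbf mf=(\int fe_i\,dv)_{i=0}^4$ are equivalent to the density, momentum and energy of $F$.

For $-1\le s\le5/4$, define spaces of functions of $x$ by
$$\|u\|_{H_s}=\|\omega_s\hat u\|_{L^2},\qquad \omega_s(\xi)=\max(|\xi|^s,|\xi|^2),$$
$$\|u\|_Y=\|u\|_{L^\infty}+\|\nabla u\|_{L^3}+\|\nabla^2u\|_{L^2}.$$
Thus $H_0=H^2$ and $H_{-1}\supset L^1\cap H^2$. For a space $E$ of functions of $x$ put
$$\|f\|_{[E]}=\operatorname*{ess\,sup}_v\ \langle v\rangle^5\|f(\cdot,v)\|_E .$$
Write $X_s=[H_s]$, with norm $\|\cdot\|_s$, and write $\|f\|_Y$ for $\|f\|_{[Y]}$. The norms $\|f\|_s$ decrease as $s$ increases, and $\|f\|_Y\le C\|f\|_{5/4}$.

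A *solution* is a real function $f\in C_t(L^2_vH_0)$, locally bounded in $X_0$, that satisfies Duhamel's formula for (1.1). A solution on $[0,\infty)$ is *$(R,\delta)$-admissible* if
$$\int_0^\infty\|f(t)\|_Y^2\,dt\le R,\qquad \sup_t\|f(t)\|_{3/4}\le\delta .$$
The first bound is of Ladyzhenskaya–Prodi–Serrin type, and $R$ may be large. The second is a small Mach number condition. The $L^2$ norm need not be small.

### 1.3 Results

**Theorem 1.** For every $R\ge1$ there are $\gamma,\delta,C>0$ and a set $\mathcal G\subset X_0$, containing $0$ and invariant under rigid motions, with the following properties.

**(a)** Each $g\in\mathcal G$ satisfies $\mu+\sqrt\mu g\ge0$ and generates a global solution that stays in $\mathcal G$.

**(b)** For all $g,g'\in\mathcal G$,
$$\|g-g'\|_0\le C\,\|\widehat{\mathbf mg}-\widehat{\mathbf mg'}\|_{L^2(|\xi|\le1)}.$$

**(c)** Let $f$ be any $(R,\delta)$-admissible solution and let $t_0=C\log(2+\|f(0)\|_0)$. There is a solution $g:[t_0,\infty)\to\mathcal G$ with
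$$\|f(t)-g(t)\|_0\le Ce^{-\gamma(t-t_0)}.$$

By (b), $g=G[\mathbf mg]$ on $\mathcal G$ for a single Lipschitz map $G$. The moments of solutions in $\mathcal G$ therefore satisfy the exact closed system
$$\partial_tm+\operatorname{div}_x\mathbf m\big(v\,G[m]\big)=0.$$
The exponential rate is what gives (c) its content, since in general $f$ itself decays at best algebraically.

The Navier–Stokes scaling with Knudsen number $\varepsilon\in(0,1]$ is
$$f(t,x,v)=\varepsilon\tilde f(\varepsilon^2t,\varepsilon x,v).\tag{1.2}$$

**Corollary 2.** There is an absolute constant $\eta>0$ with the following properties.

**(i)** Take $R=1$. Every solution with $\|f(0)\|_0\le\eta$ converges exponentially to a solution in $\mathcal G$. So does every solution, of any initial size, that tends to $0$ in $X_0$.

**(ii)** Let $f^\varepsilon$ be solutions with $\sup_{t\le T}\|\tilde f^\varepsilon(t)\|_0\le M_0$ and $\|\tilde f^\varepsilon(T)\|_0\le\eta$. There is one class $\mathcal G$, depending only on $M_0$ and $T$, which for all small $\varepsilon$ contains a solution $g^\varepsilon$ with
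$$\|\tilde f^\varepsilon(t)-\tilde g^\varepsilon(t)\|_0\le e^{-ct/\varepsilon^2}\qquad\text{for all }t\ge C\varepsilon^2|\log\varepsilon|.$$

By [GT, Theorem 1], every global $H^2$ solution of the incompressible Navier–Stokes–Fourier system is the limit in $L^\infty(\mathbb R_+;X_0)$ of the $\tilde f^\varepsilon$ with the corresponding well-prepared data. Hence (ii) applies to every such flow that tends to $0$ in $H^2$, whatever its size.

For localized perturbations we obtain a manifold.

**Theorem 3.** There is $\sigma>0$ such that for each $0<\gamma\le\sigma$ there exist

* a Fourier multiplier $\chi$ whose symbol is an orthogonal projection of $\mathbb C^5$, equal to $I$ for $|\xi|\le c\sqrt\gamma$ and to $0$ for $|\xi|\ge C\sqrt\gamma$;
* a neighbourhood $\mathcal U$ of $0$ in $\chi(H_{-1})^5$;
* a Lipschitz map $G:\mathcal U\to X_{-1}$ with $G(0)=0$ and $\chi\mathbf mG(m)=m$,

such that $\mathcal M=G(\mathcal U)$ has property (a) of Theorem 1. Moreover, if $\|f(0)\|_{-1}$ is small, there is exactly one solution $g:[0,\infty)\to\mathcal M$ with $\|f(t)-g(t)\|_{-1}=O(e^{-\gamma t})$. It satisfies
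$$\|f(t)-g(t)\|_{-1}\le Ce^{-\gamma t}\operatorname{dist}_{X_{-1}}(f(0),\mathcal M).$$

Let $\mathrm{CE}_N[m]$ be the Chapman–Enskog series, expanded about $\mu$ and truncated at total order $N$ in amplitudes and derivatives. It is defined in §5.

**Theorem 4.** Let $\tilde m:\mathbb R^3\to\mathbb R^5$ be a Schwartz function, let $N\ge1$, and let $\varepsilon\to0$.

**(a)** If $\|\tilde m\|_{H^2}$ is small and $m^\varepsilon=\varepsilon\tilde m(\varepsilon x)$, then $\operatorname{dist}_{X_0}(\mathrm{CE}_N[m^\varepsilon],\mathcal G)=O(\varepsilon^{N-1/2})$.

**(b)** If $m^\varepsilon=\varepsilon^3\tilde m(\varepsilon x)$, the map $G$ of Theorem 3 satisfies $\|G(\chi m^\varepsilon)-\mathrm{CE}_N[m^\varepsilon]\|_{-1}=O(\varepsilon^{N+1/2})$.

In both classes the long waves of the moments determine the short waves. Some restriction on the moment fields is unavoidable.

**Theorem 5.** Let $\mathcal C\subset X_0$ be forward invariant, and suppose $\|f\|_0\le\ell\,\|\mathbf mf\|_{H_0}$ on $\mathcal C$. There is $k=k(\ell)$ such that no $f_0\in\mathcal C$ with $0<\|f_0\|_0\le\eta$ has $\widehat{\mathbf mf_0}=0$ on $\{|\xi|<k\}$. In particular, no invariant Lipschitz graph through $0$ lies over a full $H^2$ neighbourhood of moment fields.

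**Scope.** The construction is near a Maxwellian and says nothing about flows while their Mach number is of order one. As is usual for slow manifolds, $\mathcal G$ and $\mathcal M$ depend on choices. We do not claim that the rates are sharp.

### 1.4 Method

The real parts of the spectrum of $B$ fill an interval $[-\sigma,0]$, so the gap condition of inertial manifold theory [Z] fails everywhere. We define each class by flowing out a hypersurface of long-wave states, as in the integral manifolds of [CFNT]. A decreasing norm separates states of different ages. Slow amplitudes are also used as a clock, in a different way, in [Ko].

Integrability in time replaces the gap. In Theorem 3 the coefficients of the linearized equation are integrable, and we use a dichotomy in the manner of Levinson [Le]. In Theorem 1 they are only square integrable, with large norm, and we use no dichotomy. Determination comes from a Dirichlet quotient, as in backward uniqueness [BT]. Attraction comes from Hörmander's weighted duality method [H], with a decay rate that decreases in time according to the size of the solution.

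## 2. Preliminaries

In this section $c$ and $C$ are absolute constants.

### 2.1 Classical facts

**(F1)** (Grad's estimates; see [U] and [G2, Lemma 3].) The operator $L=-\nu+K$ is self-adjoint and nonpositive on $L^2_v$, and invertible on $(\ker L)^\perp$. Here $\nu_0\le\nu(v)\simeq\langle v\rangle$. The kernel of $K$ satisfies $\sup_v\int|K(v,u)|^2du<\infty$ and
$$\int|K(v,u)|\frac{w(v)}{w(u)}\,du\le\frac{C_w}{\langle v\rangle}\qquad\text{for } w=\langle v\rangle^l\ (l\ge0)\ \text{ and for } w=e^{|v|^2/5}.$$

**(F2)** We have $\mathbf m\Gamma=0$. If multiplication $E_1\times E_2\to E$ is bounded, then $\|\nu^{-1}\Gamma(f,g)\|_{[E]}\le C\|f\|_{[E_1]}\|g\|_{[E_2]}$. The same holds with any exponent $l\ge0$ in place of $5$. This follows from Minkowski's inequality and $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$.

**(F3)** ([EP, U, BU]; see also the appendix of [GT].) Let $B(\xi)=L-iv\cdot\xi$ on $L^2_v$. There are $\xi_0,\sigma_0>0$ such that
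$$e^{tB(\xi)}=\mathbf 1_{|\xi|\le\xi_0}\sum_{j=1}^4e^{t\lambda_j(|\xi|)}\mathsf P_j(\xi)+O(e^{-\sigma_0t})$$
in operator norm, uniformly in $\xi$. The $\lambda_j$ are continuous, and $-\operatorname{Re}\lambda_j\simeq|\xi|^2$. The $\mathsf P_j(\xi)$ are mutually annihilating projections that commute with $B(\xi)$, are equivariant under rotations, and satisfy $B(\xi)\mathsf P_j=\lambda_j\mathsf P_j$. Finally, $\mathsf P_j(\xi)=\mathsf P_j^0(\xi/|\xi|)+O(|\xi|)$, where the $\mathsf P^0_j$ are orthogonal projections with sum $\Pi$.

**(F4)** ([DHWY, Proposition 2.1].) If $F(0)\ge0$ and $\langle v\rangle^5f(0)\in L^\infty_{x,v}$, there is a unique local solution in this class, and it has $F\ge0$. Its lifespan depends only on the norm of the data. Hence our solutions preserve nonnegativity.

Hölder's and Sobolev's inequalities give
$$\|\nabla(uu')\|_{L^2}\le C\|u\|_Y\|\nabla u'\|_{L^2},\qquad \|\nabla^2(uu')\|_{L^2}\le C\|u\|_Y\|u'\|_{H_1}.$$
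By duality, $Y$ also multiplies $\dot H^{-1}$. So multiplication is bounded $Y\times H_s\to H_s$ for $s=-1,0,1$. Since $\dot H^{3/4}\subset L^4$, it is also bounded $H_{3/4}\times H_{3/4}\to H_0$. By (F2),
$$\begin{aligned}\|\nu^{-1}\Gamma(f,g)\|_s&\le C\|f\|_Y\|g\|_s\qquad(s=-1,0,1),\\ \|\nu^{-1}\Gamma(f,g)\|_0&\le C\|f\|_{3/4}\|g\|_{3/4}.\end{aligned}\tag{2.1}$$

### 2.2 Slow and fast parts

Shrink $\xi_0$ and $\sigma_0$ so that $\xi_0\le1$ and $\|\sum_j\mathsf P_j(\xi)-\Pi\|\le1/2$. Then
$$|\mathbf m\varphi|\ge\tfrac12\|\varphi\|_{L^2_v}\qquad\text{for }\varphi\in\operatorname{Ran}\textstyle\sum_j\mathsf P_j(\xi).\tag{2.2}$$
Fix $\sigma>0$ smaller than $1$, $\sigma_0$, $\nu_0/2$ and all $-\operatorname{Re}\lambda_j(\xi_0)$. For $0<\gamma\le\sigma$ define the Fourier multipliers
$$P_\gamma=\sum_j\mathbf 1\{|\xi|\le\xi_0,\ \operatorname{Re}\lambda_j>-\gamma\}\,\mathsf P_j(\xi),\qquad Q_\gamma=I-P_\gamma.$$
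The symbol of $P_\gamma$ is the spectral projection of $B(\xi)$ for $\{\operatorname{Re}\lambda>-\gamma\}$. So $P_\gamma$ preserves real functions and commutes with rigid motions.

Let $H$ have norm $\|\omega\hat u\|_{L^2}$ for some positive radial weight $\omega$. On $P_\sigma[H]$ we use the Hilbert norm
$$|p|_H^2=\sum_j\|\omega\,\mathsf P_j(\xi)\hat p\|^2_{L^2_{\xi,v}},$$
written $|p|_s$ when $H=H_s$. On this real Hilbert space
$$B=-A+J,$$
where $A$ acts by $-\operatorname{Re}\lambda_j$ and $J$ by $i\operatorname{Im}\lambda_j$. These are commuting bounded operators, $A$ is symmetric, and $J$ is skew. Moreover $0\le A\le\sigma$, $A\simeq|\xi|^2$, and $P_\gamma=\mathbf 1_{A<\gamma}$.

**Lemma 2.1.** Let $\|\cdot\|$ be the norm of $[H]$. The following hold uniformly in $\omega$ and $\gamma$.

**(a)** $\|P_\gamma f(\cdot,v)\|_H\le Ce^{-|v|^2/5}\|f\|_{L^2_vH}\le Ce^{-|v|^2/5}\|\nu^{-1}f\|$. In particular $|p|_H\simeq\|p\|$.

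**(b)** If $\mathbf mr=0$, then $|A^{-1/2}P_\sigma r|_H\le C\|\nu^{-1}r\|$.

**(c)** Let $\partial_th=Bh+r$ on $[0,t]$. For integers $0\le n\le t$, let $r_n$ be the supremum of $\|\nu^{-1}r\|$ over $[n,n+1]\cap[0,t]$. Then
$$\|Q_\gamma h(t)\|\le Ce^{-\gamma t}\|Q_\gamma h(0)\|+C\sum_{n\le t}e^{-\gamma(t-n)}r_n,\tag{2.3}$$
$$\|h(t)\|\le C\|h(0)\|+C\sum_{n\le t}r_n.\tag{2.4}$$

*Proof.* Let $|K|$ be the operator with kernel $|K(v,u)|$.

(a) If $B(\xi)\varphi=\lambda\varphi$ and $\operatorname{Re}\lambda\ge-\nu_0/2$, then $|\varphi|\le2\nu^{-1}|K||\varphi|$. Hence $\|\varphi\|_\infty\le C\|\varphi\|_2$. With $w_n=\min(e^{|v|^2/5},n)$, (F1) gives
$$w_n|\varphi|\le C\langle v\rangle^{-1}\|w_n\varphi\|_\infty$$
uniformly in $n$. So $\|w_n\varphi\|_\infty$ equals the supremum over a fixed ball, and is at most $C\|\varphi\|_2$. Let $n\to\infty$, apply the result to each $\mathsf P_j(\xi)\hat f(\xi)$, and integrate in $\xi$. The second inequality holds because $\langle v\rangle^{-4}\in L^2$.

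(b) Since $\Pi r=0$, we have $\mathsf P_j\hat r=(\mathsf P_j-\mathsf P_j^0)\hat r$, and $\mathsf P_j-\mathsf P_j^0=O(|\xi|)$.

(c) For $\tau\le t$ put $y(\tau,v)=\|Q_\gamma h(\tau,\cdot,v)\|_H$ and
$$D(\tau)=e^{-\gamma\tau}\|Q_\gamma h(0)\|+\sum_{n\le\tau}e^{-\gamma(\tau-n)}r_n.$$
By (F3), $\|y(\tau)\|_{L^2_v}\le CD(\tau)$. Now use Duhamel's formula for the semigroup $e^{-\tau(\nu+v\cdot\nabla)}$. We have $\|\nu^{-1}Q_\gamma r\|\le C\|\nu^{-1}r\|$ by (a). The integral of $\nu e^{-\nu(\tau-s)}$ over $s\in[n,n+1]\cap[0,\tau]$ is at most $Ce^{-\gamma(\tau-n)}$. Therefore
$$y(\tau)\le C\langle v\rangle^{-5}D(\tau)+\int_0^\tau e^{-\nu_0(\tau-s)}|K|y(s)\,ds.$$

Since $e^{\gamma s}D(s)$ is nondecreasing, $\int_0^\tau e^{-\nu_0(\tau-s)}D(s)\,ds\le CD(\tau)$. The operator $|K|$ maps $L^2$ to $L^\infty$, and gains one power of $\langle v\rangle$ in weighted $L^\infty$. Six iterations give (2.3). This is Ukai's argument [U].

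Adding the slow part, on which $e^{tB}$ is a contraction, gives (2.4). ∎

By (2.4), $e^{tB}$ is uniformly bounded on $[H]$. By (2.4) and (2.1), solutions with $\sup_t\|f\|_Y$ small are unique.

For a function $\varphi$ on $[0,\infty)$ put
$$\mathcal L(\varphi)=\Big(\sum_{n\ge0}\sup_{[n,n+1]}|\varphi|^2\Big)^{1/2}.$$
Then $\|\varphi\|_{L^2}\le\mathcal L(\varphi)\le C\|\varphi\|_{H^1}$. The next lemma is a form of the small-data theorem of [BU].

**Lemma 2.2.** There is $\eta>0$ such that, for $0<\varepsilon\le1$ and $\|\tilde f(0)\|_0\le\eta$, the solution (1.2) exists globally and
$$\sup_t\|\tilde f\|_0^2+\int_0^\infty\|\tilde f\|_1^2\,dt\le C\|\tilde f(0)\|_0^2 .$$

*Proof.* Put $u=f/\varepsilon$, so that $\partial_tu=Bu+\varepsilon\Gamma(u,u)$. Lemma 2.1 applies to the norms $\|u\|_{(s)}=\|u(\cdot/\varepsilon,\cdot)\|_s$, whose weights are $\varepsilon^{3/2}\omega_s(\xi/\varepsilon)$. Let
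$$\|u\|_{\mathcal E}=\sup_t\|u\|_{(0)}+\varepsilon\,\mathcal L(\|u\|_{(1)}).$$
Suppose $\partial_tu=Bu+r$ with $\mathbf mr=0$, and put $D=\|u(0)\|_{(0)}+\mathcal L(\|\nu^{-1}r\|_{(0)})$. We claim that $\|u\|_{\mathcal E}\le CD$.

For $Q_\sigma u$ this follows from (2.3) and Young's inequality. For $p=P_\sigma u$, in the Hilbert norm belonging to $\|\cdot\|_{(0)}$, Lemma 2.1(b) gives
$$\frac d{dt}|p|^2+|A^{1/2}p|^2\le C\|\nu^{-1}r\|_{(0)}^2.$$
This bounds $p$ in $L^\infty_t$ and $A^{1/2}p$ in $L^2_t$ by $CD$. The equation then bounds $A^{1/2}p$ in $H^1_t$. Finally $\varepsilon\|p\|_{(1)}\le C|A^{1/2}p|$, because $\varepsilon\omega_1(\xi/\varepsilon)\le|\xi|\,\omega_0(\xi/\varepsilon)$. The claim follows.

By (2.1), $\mathcal L(\|\nu^{-1}\varepsilon\Gamma(u,u')\|_{(0)})\le C\|u\|_{\mathcal E}\|u'\|_{\mathcal E}$. The contraction principle completes the proof. ∎

### 2.3 Nonnegative long-wave states

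For $p,p'$ in the range of $P_\sigma$ define
$$\Psi(p,p')=\frac{pp'}{4\sqrt\mu},\qquad\Theta(p)=p+\Psi(p,p).$$
Then
$$\mu+\sqrt\mu\,\Theta(p)=(\sqrt\mu+p/2)^2\ge0.\tag{2.5}$$
The Fourier transform of $\Psi(p,p')$ is supported in $|\xi|\le2$. Since $2/5>1/4$, Lemma 2.1(a) and the product estimates give, for every $l$,
$$\begin{aligned}\|\langle v\rangle^l\Psi(p,p')\|_0&\le C_l\|p\|_{3/4}\|p'\|_{3/4},\\ \|\langle v\rangle^l\Psi(p,p')\|_{-1}&\le C_l\|p\|_{5/4}\|p'\|_{-1}.\end{aligned}\tag{2.6}$$

**Lemma 2.3.** Let $g$ be a solution on $[0,1]$ with $g(0)=\Theta(p)$ and $\sup_t\|g\|_Y$ small. Put $h(\tau)=g(\tau)-\Theta(e^{\tau B}p)$ for $0\le\tau\le1$.

* If $\|p\|_{3/4}$ is small, then $\|h(\tau)\|_0\le C\tau\|p\|_{3/4}^2$.
* If $\|p\|_{-1}$ is small and $g$ is bounded in $X_{-1}$, then $\|h(\tau)\|_{-1}\le C\tau\|p\|_{5/4}\|p\|_{-1}$.

*Proof.* Let $\pi=e^{tB}p$. Then $h(0)=0$ and $\partial_th=Bh+\Gamma(g+\Theta(\pi),h)+r$, where
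$$r=\Gamma(\Theta(\pi),\Theta(\pi))+B\Psi(\pi,\pi)-2\Psi(B\pi,\pi).$$
Every factor in $r$ has bounded frequency and decays rapidly in $v$. By Lemma 2.1(a), (2.6) and (F2) with exponent $6$, we get $\|r\|_0\le C\|p\|_{3/4}^2$ in the first case and $\|r\|_{-1}\le C\|p\|_{5/4}\|p\|_{-1}$ in the second. No factor $\nu^{-1}$ is needed here.

The Duhamel integral of $r$ is therefore at most $C\tau\sup\|r\|$. The term $\Gamma(g+\Theta(\pi),h)$ is absorbed using (2.4) and (2.1). ∎

## 3. Proof of Theorem 1 and Corollary 2

In this section $\|\cdot\|=\|\cdot\|_0$ and $|\cdot|=|\cdot|_0$.

### 3.1 Slow differences stay slow

**Lemma 3.1.** There is an absolute constant $C_0$ such that the following holds for each $R\ge1$ and all sufficiently small $\kappa>0$, depending on $R$. Suppose
$$\partial_th=Bh+\Gamma(a,h),\qquad\int_0^\infty\|a\|_Y^2\,dt\le12R,\qquad\sup_t\|a\|_Y\le\kappa.$$
Put $p=P_\sigma h$, $q=Q_\sigma h$ and $\Lambda=|A^{1/2}p|^2/|p|^2$. If
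$$p(0)\ne0,\qquad\|q(0)\|\le\kappa|p(0)|,\qquad\Lambda(0)\le\tfrac{\sigma}{16}e^{-C_0R},$$
then $\|q(t)\|\le C_0\kappa|p(t)|$ for all $t\ge0$.

*Proof.* All constants in this proof are absolute. Let $[0,T]$ be an interval on which $p\ne0$ and $\Lambda\le\sigma/4$. Fix $t\le T$ and put
$$S=\sup_{s\le t}e^{-\sigma(t-s)/2}\|h(s)\|.$$
We have $\frac d{ds}|p|\ge-\frac\sigma4|p|-C\kappa\|h\|$. Integrating from $s$ to $t$ gives
$$e^{-\sigma(t-s)/2}|p(s)|\le|p(t)|+C\kappa S.$$
By (2.3) and the assumption on $q(0)$,
$$e^{-\sigma(t-s)/2}\|q(s)\|\le C\kappa S.$$
For small $\kappa$ these imply $S\le C|p(t)|$. Hence
$$\|q(t)\|\le C\kappa|p(t)|,\qquad|p(t)|\ge ce^{-\sigma t/2}\|h(0)\|.\tag{3.1}$$

Next, $\dot p=(-A+J)p+z$ with $z=P_\sigma\Gamma(a,h)$. Apply Lemma 2.1(b) and (2.1) with $s=1$:
$$|z|\le C|A^{-1/2}z|_1\le C\|a\|_Y\|h\|_1\le C\|a\|_Y\big(|A^{1/2}p|+\|q\|\big).$$
Since $J$ is skew and commutes with $A$,
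$$\dot\Lambda=\frac{-2|(A-\Lambda)p|^2+2\langle z,(A-\Lambda)p\rangle}{|p|^2}\le\frac{|z|^2}{2|p|^2}\le C\|a\|_Y^2(\Lambda+\kappa^2).$$
Gronwall's inequality gives $\Lambda\le e^{C_0R}(\Lambda(0)+\kappa^2)\le\sigma/8$ on $[0,T]$, if $C_0$ is large and $\kappa$ is small. By (3.1) and the continuity of $p$, we may therefore take $T$ arbitrarily large. ∎

### 3.2 The class $\mathcal G$

Put
$$b=\tfrac\sigma{64}e^{-C_0R},\qquad P^\sharp=P_{2b}-P_b\ne0.$$
The number $\delta$ will be small depending on $R$. For the rest of this section, $c$ and $C$ may depend on $R$ but not on $\delta$, unless stated otherwise. Define
$$\Sigma=\big\{\Theta(p):\ p\in P_{2b}X_0,\ \ |P^\sharp p|=\delta,\ \ \|p\|_{3/4}\le\delta^{2/3}\big\}.$$

*Let $\mathcal G$ consist of $0$ and of all values $g(t)$, $t\ge0$, of all $(3R,\delta^{2/3})$-admissible solutions with $g(0)\in\Sigma$.*

This set is forward invariant and invariant under rigid motions. Nonnegativity follows from (2.5) and (F4). This proves (a).

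### 3.3 Proof of (b)

Write two nonzero elements of $\mathcal G$ as $g(t+\tau)$ and $g'(t)$, where $t,\tau\ge0$ and the initial states $g(0)=\Theta(p)$ and $g'(0)=\Theta(p')$ lie in $\Sigma$. Let $\bar\tau=\min(\tau,1)$. We claim that there is $\pi\in P_{2b}X_0$ with
$$\|\pi\|_{3/4}\le C\delta^{2/3},\qquad\|g(\tau)-\Theta(\pi)\|\le C\delta^{4/3}\bar\tau,\qquad|P^\sharp\pi|\le\delta-c\delta\bar\tau.\tag{3.2}$$

If $\tau\le1$, take $\pi=e^{\tau B}p$. The claim follows from Lemma 2.3 and the bound $|P^\sharp\pi|\le e^{-b\tau}\delta$.

If $\tau>1$, take $\pi=P_{2b}g(\tau)$. By (2.1) and (2.6), each of $\nu^{-1}\Gamma(g,g)$, $\Psi(p,p)$ and $\Psi(\pi,\pi)$ is $O(\delta^{4/3})$ in $X_0$. So (2.3) gives $\|Q_{2b}g(\tau)\|\le C\delta^{4/3}$, and Duhamel's formula gives $|P^\sharp g(\tau)|\le e^{-b}\delta+C\delta^{4/3}$. This proves (3.2).

Put $u=\pi-p'\in P_{2b}X_0$. Since $|P^\sharp p'|=\delta$, (3.2) gives $|u|\ge c\delta\bar\tau$. The difference $h=g(\cdot+\tau)-g'$ satisfies
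$$h(0)=u+\Psi(\pi+p',u)+\big(g(\tau)-\Theta(\pi)\big).$$
Therefore
$$\|h(0)-u\|\le C\delta^{1/3}|u|.\tag{3.3}$$
To compare $g(t)$ with $0$, take $h=g$ and $u=p$. Then (3.3) holds again.

If $u=0$, then $h=0$ by uniqueness. Otherwise (3.3) gives $\Lambda(0)\le3b$ for small $\delta$. Lemma 3.1 then applies, with $a$ the sum of the two solutions and $\kappa=C\delta^{1/3}$. Using (2.2), we conclude that
$$\|\widehat{\mathbf mh}(t)\|_{L^2(|\xi|\le1)}\ge c|P_\sigma h(t)|-C\|Q_\sigma h(t)\|\ge c'\|h(t)\|.$$
This is (b). ∎

### 3.4 Decaying solutions with long-wave initial data

Let $M\ge1$ and let $\alpha>0$ be a measurable function on $[0,\infty)$. Put
$$\beta(t)=\frac b2\exp\Big(-M\int_0^t\alpha^2\Big),\qquad\phi(t)=\int_0^t\beta,\qquad\|h\|_W=\mathcal L\big(e^{\phi}\|h\|\big).$$

**Lemma 3.2.** Assume $M\alpha^2\le\beta$. There is a linear operator $\mathcal T$, defined on sources $r$ with $\mathbf mr=0$ and $\|\alpha^{-1}\nu^{-1}r\|_W<\infty$, such that $h=\mathcal Tr$ satisfies
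$$\partial_th=Bh+r,\qquad h(0)\in P_bX_0,\qquad\|h\|_W\le C_1M^{-1/2}\|\alpha^{-1}\nu^{-1}r\|_W.$$
The constant $C_1$ is absolute.

*Proof.* Note that $\alpha\le M^{-1/2}$ and $0\le\dot\phi\le\sigma/2$. Define the fast part $Q_\sigma h$ by solving forward from $Q_\sigma h(0)=0$. It obeys the stated bound by (2.3) and Young's inequality.

Seek the slow part in the form $P_\sigma h=e^{-\phi}e^{tJ}w$. The equation becomes
$$\dot w+(A-\beta)w=\alpha A^{1/2}u,\qquad u=\alpha^{-1}e^{\phi}e^{-tJ}A^{-1/2}P_\sigma r.\tag{3.4}$$
By Lemma 2.1(b), $\|u\|_{L^2_t}$ is at most an absolute constant times $\|\alpha^{-1}\nu^{-1}r\|_W$.

Consider test functions $z\in C^1_c([0,\infty);P_\sigma X_0)$ with $P_bz(0)=0$, and put $\mathcal Dz=-\dot z+(A-\beta)z$. Integrating the cross term by parts gives
$$\int_0^\infty|\mathcal Dz|^2=\int_0^\infty\Big(|\dot z|^2+|(A-\beta)z|^2-\dot\beta|z|^2\Big)+\big\langle(A-\beta(0))z(0),z(0)\big\rangle.$$
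The boundary term is nonnegative, and $-\dot\beta=M\alpha^2\beta$. For every real $a\ge0$,
$$(a-\beta)^2+M\alpha^2\beta\ge\tfrac12M\alpha^2a.$$
Indeed, if $a\le2\beta$ the second term suffices. If $a>2\beta$, then $(a-\beta)^2\ge a\beta/2\ge M\alpha^2a/2$. By the spectral theorem,
$$\|\mathcal Dz\|_{L^2_t}^2\ge\tfrac M2\|\alpha A^{1/2}z\|_{L^2_t}^2.$$

Consequently $\mathcal Dz\mapsto\int\langle u,\alpha A^{1/2}z\rangle\,dt$ is a well-defined functional of norm at most $(2/M)^{1/2}\|u\|_{L^2_t}$. Let $w$ be its Riesz representative in the closure of the range of $\mathcal D$. Then $w$ is linear in $u$, and $\|w\|_{L^2_t}\le(2/M)^{1/2}\|u\|_{L^2_t}$.

Test functions vanishing at $0$ show that $w$ solves (3.4). The equation then bounds $\|w\|_{H^1_t}$, and hence $\mathcal L(|w|)$, by an absolute constant times $M^{-1/2}\|u\|_{L^2_t}$. General test functions give $\langle w(0),z(0)\rangle=0$ whenever $P_bz(0)=0$. Thus $w(0)\in P_bX_0$. ∎

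### 3.5 Proof of (c)

Let $f$ be $(R,\delta)$-admissible. By (2.3) and (2.1),
$$\|Q_bf(t)\|\le Ce^{-bt}\|f(0)\|+C\delta^2.$$
This is at most $\delta$ at time $t_0$, provided the constant in the definition of $t_0$ is large in terms of $R$ and $\delta$. Shift time so that $t_0=0$. Then $f$ is still admissible, and $\|Q_bf(0)\|\le\delta$.

Let $M$ be a large absolute constant, fixed below. Put
$$\gamma=\tfrac b2e^{-3MR},\qquad\alpha(t)=\|f(t)\|_Y+\delta^{2/3}e^{-\gamma t}.$$
For small $\delta$ we have $\int\alpha^2\le2R+\delta^{4/3}/\gamma\le3R$ and $M\alpha^2\le\gamma$. So $\beta\ge\gamma$ and $\phi(t)\ge\gamma t$, and Lemma 3.2 applies.

Fix $\zeta\in P^\sharp X_0$ with $|\zeta|=\delta$. For $y\in P_bX_0$ put
$$p(y)=P_bf(0)+\zeta+y,\qquad d(y)=\zeta-Q_bf(0)+\Psi(p(y),p(y)).$$
These definitions give $f(0)+y+d(y)=\Theta(p(y))$.

On the ball $\|y\|+\|h\|_W\le\delta^{3/4}$ consider the map
$$(y,h)\longmapsto\Big((\mathcal Tr)(0)-P_bd(y),\ \ e^{tB}Q_bd(y)+\mathcal Tr\Big),\qquad r=\Gamma(2f+h,h).$$

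*Dependence on $h$.* On this ball $\|h(t)\|_Y\le\delta^{2/3}e^{-\gamma t}$. For two elements of the ball,
$$r-r'=\Gamma(2f+h+h',h-h'),\qquad\|2f+h+h'\|_Y\le2\alpha.$$
By (2.1) and Lemma 3.2, the Lipschitz constant in $h$ is at most an absolute constant times $M^{-1/2}$. Fix $M$ so that this is at most $1/2$.

*Dependence on $y$.* We have $\|p(y)\|_{3/4}\le C\delta^{3/4}$. By (2.6), $d$ has Lipschitz constant $C\delta^{3/4}$, and $\|d(0)\|\le C\delta$. Also $\|e^{tB}Q_bd\|_W\le C\|d\|$, by (2.3) and $\dot\phi\le b/2$.

For small $\delta$ the map thus has Lipschitz constant at most $1/2$, and it moves $(0,0)$ by $O(\delta)$. It has a fixed point $(y,h)$ in the ball.

At the fixed point $h(0)=y+d(y)$ and $\partial_th=Bh+\Gamma(2f+h,h)$. So $g=f+h$ solves (1.1), with $g(0)=\Theta(p(y))$. Since $P^\sharp p(y)=\zeta$ and $\|p(y)\|_{3/4}\le\delta^{2/3}$, we have $g(0)\in\Sigma$. Moreover
$$\|g\|_Y\le\alpha,\qquad\|g\|_{3/4}\le\delta+\delta^{3/4}\le\delta^{2/3},$$
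so $g$ is $(3R,\delta^{2/3})$-admissible. Hence $g(t)\in\mathcal G$, and $\|f(t)-g(t)\|\le\delta^{3/4}e^{-\gamma t}$. Theorem 1 is proved. ∎

### 3.6 Proof of Corollary 2

Decrease $\eta$ if necessary. By Lemma 2.2 with $\varepsilon=1$, data with $\|f(0)\|_0\le\eta$ give $(1,\delta)$-admissible solutions. Together with a time shift, this proves (i).

Under the scaling (1.2), at corresponding times,
$$\|f\|_Y\le\varepsilon\|\tilde f\|_Y,\qquad\|f\|_{3/4}\le\varepsilon^{1/4}\|\tilde f\|_{3/4},\qquad\varepsilon^{3/2}\|\tilde f\|_0\le\|f\|_0\le\varepsilon^{-1/2}\|\tilde f\|_0.\tag{3.5}$$
In (ii), apply Lemma 2.2 from time $T$ onward. By (3.5),
$$\int_0^\infty\|f^\varepsilon\|_Y^2\,dt\le R:=C(1+M_0^2T),\qquad\sup_t\|f^\varepsilon\|_{3/4}=O(\varepsilon^{1/4}),$$
with $C$ absolute. For small $\varepsilon$, Theorem 1(c) applies with $t_0=O(|\log\varepsilon|)$. It gives
$$\|\tilde f^\varepsilon(t)-\tilde g^\varepsilon(t)\|_0\le C\varepsilon^{-3/2}e^{-\gamma(t/\varepsilon^2-t_0)},$$
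which implies (ii). ∎

## 4. Proof of Theorem 3

In this section $\|\cdot\|=\|\cdot\|_{-1}$, $P=P_\gamma$ and $Q=Q_\gamma$. The parameter $\rho>0$ is small. Constants may depend on $\gamma$ but not on $\rho$.

**Step 1: decay.** For $|\xi|\le1$ we have $|\xi|^{9/4}e^{-ct|\xi|^2}\le C\langle t\rangle^{-9/8}$. Combining this with (2.3), in the notation of Lemma 2.1(c), gives
$$\|h(t)\|_{5/4}\le C\langle t\rangle^{-9/8}\|h(0)\|+C\sum_{n\le t}\langle t-n\rangle^{-9/8}r_n.\tag{4.1}$$
By (2.1), (2.4) and (4.1), the contraction principle applies to (1.1) in the norm $\sup_t(\|f\|+\langle t\rangle^{9/8}\|f\|_{5/4})$. Small data thus give global solutions, which depend continuously on the data and satisfy
$$\|f(t)\|+\langle t\rangle^{9/8}\|f(t)\|_{5/4}\le C\|f(0)\|.\tag{4.2}$$

**Step 2: a dichotomy without a gap.** Let $h=g-g'$, where $g$ and $g'$ are solutions with data of norm $O(\rho)$. Put $S_T=\sup_{t\le T}e^{\gamma t}\|h(t)\|$. On $[0,T]$ the source $r=\Gamma(g+g',h)$ satisfies
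$$r_n\le C\rho\langle n\rangle^{-9/8}e^{-\gamma n}S_T.$$
Estimate $Qh$ forward from $0$ by (2.3). Estimate $Ph$ backward from $T$, using $\|e^{-tB}P\|\le Ce^{\gamma t}$ for $t\ge0$. For $t\le T$ this gives
$$\begin{aligned}e^{\gamma t}\|Qh(t)\|&\le C\|Qh(0)\|+C\rho S_T,\\ e^{\gamma t}\|Ph(t)\|&\le Ce^{\gamma T}\|Ph(T)\|+C\rho\langle t\rangle^{-1/8}S_T.\end{aligned}\tag{4.3}$$
Adding these and absorbing the small terms, we obtain, for any $d\ge0$,
$$\|Qh(0)\|\le d+O(\rho)\|h(0)\|\quad\Longrightarrow\quad S_T\le C\big(d+e^{\gamma T}\|Ph(T)\|\big).\tag{4.4}$$
When $d=0$, the first line of (4.3) then gives
$$\|Qh(T)\|\le C\rho\|Ph(T)\|\qquad\text{for all }T\ge0.\tag{4.5}$$

**Step 3: the flow-out of a sphere is a graph.** On $PX_{-1}$ define the equivalent norm
$$\mathcal N(p)=|p|_{-1}+\int_0^\infty|e^{tB}p|_{5/4}\,dt.$$
Let $\Sigma'=\{\Theta(p):\mathcal N(p)=\rho\}$. *Let $\mathcal M$ consist of $0$ and the forward orbits of all points of $\Sigma'$.* It has property (a) by (2.5), (F4) and (4.2).

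Let $g(0)=\Theta(p)\in\Sigma'$, and put $I(\tau)=\int_0^\tau|e^{tB}p|_{5/4}\,dt$. Then
$$\mathcal N(e^{\tau B}p)\le\rho-I(\tau),\qquad I(\tau)\ge c\min(\tau,1)\,|p|_{5/4}.$$
We claim that
$$\|g(\tau)-\Theta(e^{\tau B}p)\|\le C\rho\,I(\tau).\tag{4.6}$$

For $\tau\le1$ this is Lemma 2.3. For $\tau>1$, let $a_n$ be the supremum of $\|g\|_{5/4}$ on $[n,n+1]\cap[0,\tau]$. The function $g-e^{tB}p$ solves the linear equation with datum $\Psi(p,p)$, of norm at most $C\rho I(\tau)$, and with a source satisfying $r_n\le C\rho a_n$. Summing (4.1) over unit intervals gives
$$\sum_{n\le\tau}a_n\le CI(\tau)+C\rho\sum_{n\le\tau}a_n.$$
So $\sum a_n\le CI(\tau)$, and (2.4) gives $\|g(\tau)-e^{\tau B}p\|\le C\rho I(\tau)$. By (2.6), the term $\Psi(e^{\tau B}p,e^{\tau B}p)$ obeys the same bound. This proves (4.6).

Now let $g'(0)=\Theta(p')\in\Sigma'$ and put $u=e^{\tau B}p-p'$. Then $\mathcal N(u)\ge I(\tau)$. By (4.6) and (2.6),
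$$\|g(\tau)-g'(0)-u\|\le C\rho\|u\|.$$
Since $Qu=0$, (4.5) applies to $h=g(\cdot+\tau)-g'$. It also applies to $h=g$. Therefore
$$\mathcal M=\{z+\Phi(z):z\in P\mathcal M\}$$
for a map $\Phi$ into $QX_{-1}$ with $\Phi(0)=0$ and $\operatorname{Lip}\Phi\le C\rho$.

**Step 4: $P\mathcal M$ contains the ball $\{\mathcal N\le\rho/2\}$.** On $\{\mathcal N\le\rho\}$, the map $P\Theta$ is the identity plus a map with Lipschitz constant $O(\rho)$. So $\Theta(\{\mathcal N<\rho\})$ is a graph $Qf=\theta(Pf)$ over an open set containing $\{\mathcal N\le\rho/2\}$, with $\operatorname{Lip}\theta\le C\rho$.

Fix $z\ne0$ with $\mathcal N(z)\le\rho/2$. Let $\mathcal I$ be the set of $T\ge0$ for which some solution satisfies
$$g(0)=\Theta(p),\qquad\mathcal N(p)\le\rho,\qquad Pg(T)=z.$$
Then $0\in\mathcal I$. The set $\mathcal I$ is bounded, since (4.2) gives $\|z\|_{5/4}\le C\rho\langle T\rangle^{-9/8}$.

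It is also closed. Suppose $T_n\to T$, with corresponding solutions $g_n$. The functions $Pg_n$ are uniformly Lipschitz in time, so $Pg_n(T)\to z$. By (4.4) with $d=0$, the data $g_n(0)=\Theta(p_n)$ converge, and hence so do the $p_n$. Their limit shows that $T\in\mathcal I$.

Let $T=\max\mathcal I$, with corresponding $g$ and $p$. Suppose $\mathcal N(p)<\rho$. For $T<T'\le T+1$ consider the following equation on $[0,T']$, in which $r=\Gamma(2g+h,h)$:
$$\begin{aligned}h(t)={}&e^{tB}\big[\theta(Pg(0)+Ph(0))-\theta(Pg(0))\big]+\int_0^te^{(t-s)B}Qr\,ds\\&+e^{(t-T')B}\big(z-Pg(T')\big)-\int_t^{T'}e^{(t-s)B}Pr\,ds.\end{aligned}$$
By the estimates of Step 2, the right side has Lipschitz constant at most $1/2$ in the norm $S_{T'}$, on a small ball whose radius is independent of $T'$. Its value at $h=0$ tends to $0$ as $T'\downarrow T$. So it has a fixed point when $T'$ is close to $T$.

The solution $g+h$ then shows that $T'\in\mathcal I$, a contradiction. Hence $\mathcal N(p)=\rho$ and $z\in P\mathcal M$.

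**Step 5: asymptotic phase.** Let $\|f(0)\|\le c_1\rho$, with $c_1$ so small that $\mathcal N(Pf(t))\le\rho/2$ for all $t$. Put
$$d(t)=\|Qf(t)-\Phi(Pf(t))\|.$$
Then $d(t)\le Cc_1\rho$ and $d(0)\le C\operatorname{dist}(f(0),\mathcal M)$. For every $g\in\mathcal M$,
$$\|Q(g-f(t))\|\le d(t)+C\rho\|g-f(t)\|.$$

For each integer $n\ge1$, Step 4 gives a solution $g_n$ in $\mathcal M$ with $Pg_n(n)=Pf(n)$. Either $g_n\equiv0$, or $g_n(s_n)\in\Sigma'$ at some time $s_n\le n$.

If $s_n\ge0$, then (4.4) on $[s_n,n]$ gives $\|g_n(s_n)-f(s_n)\|\le Cd(s_n)$. Hence $\|g_n(s_n)\|\le Cc_1\rho$, which is impossible on $\Sigma'$ when $c_1$ is small. So $g_n(t)\in\mathcal M$ for all $t\ge0$, and (4.4) gives
$$\sup_{0\le t\le n}e^{\gamma t}\|g_n(t)-f(t)\|\le Cd(0).\tag{4.7}$$

Let $n'>n$. Apply (4.4) with $d=0$ to $g_{n'}-g_n$. Then apply (4.3) to $g_{n'}-f$ with $T=n'$, and use (4.7). We obtain
$$\|g_{n'}(0)-g_n(0)\|\le Ce^{\gamma n}\|P(g_{n'}-f)(n)\|\le C\langle n\rangle^{-1/8}d(0).$$
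So $g_n(0)$ converges. For small $c_1$ we have $\mathcal N(Pg_n(0))\le\rho/2$, and the graph of $\Phi$ over this ball is closed. The limit therefore lies in $\mathcal M$. Passing to the limit in (4.7) gives the required solution $g$.

**Step 6: uniqueness.** Let $h$ be the difference of two solutions in $\mathcal M$, and suppose $S_\infty<\infty$. For $\gamma'<\gamma$ we have $e^{(t-T)B}P_{\gamma'}h(T)\to0$ as $T\to\infty$. Hence
$$P_{\gamma'}h(t)=-\int_t^\infty e^{(t-s)B}P_{\gamma'}r\,ds.$$
It follows that $e^{\gamma t}\|P_{\gamma'}h(t)\|\le C\langle t\rangle^{-1/8}S_\infty$, uniformly in $\gamma'$. As $\gamma'\uparrow\gamma$, $P_{\gamma'}\to P$ strongly. Thus $e^{\gamma T}\|Ph(T)\|\to0$, and (4.4) gives $h=0$.

**Step 7: moments as coordinates.** Let $\chi(\xi)$ be the orthogonal projection of $\mathbb C^5$ onto $\mathbf m(\operatorname{Ran}P(\xi))$. By (2.2) and (F3), it has the stated properties, and $\mathbf m:PX_{-1}\to\chi(H_{-1})^5$ is an isomorphism.

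The map $z\mapsto\chi\mathbf m(z+\Phi(z))$ differs from this isomorphism by a map with Lipschitz constant $O(\rho)$. It is therefore bi-Lipschitz on $P\mathcal M$. By Step 4 and the contraction principle, its image $\mathcal U$ contains a ball about $0$. Composing its inverse with $z\mapsto z+\Phi(z)$ defines $G$. ∎

## 5. The Chapman–Enskog series

A *monomial of order $n$* is an expression
$$\varphi(v)\,\partial^{\alpha_1}m_{j_1}\cdots\partial^{\alpha_k}m_{j_k},\qquad k\ge1,\quad k+\sum_i|\alpha_i|=n,$$
where $\langle v\rangle^l\varphi\in L^\infty$ for every $l$. This class of functions $\varphi$ is preserved by $\Gamma$ and by multiplication by $v$. It is also preserved by $L^{-1}(I-\Pi)$, as one sees by iterating $\varphi=\nu^{-1}(K\varphi-L\varphi)$ and using (F1).

Put $Z_1[m]=\sum_im_ie_i$ and $V_n=-\mathbf m(v\cdot\nabla_xZ_n)$. For $n\ge2$ define $Z_n$ by
$$LZ_n=v\cdot\nabla_xZ_{n-1}+\sum_{i+j=n}\big(DZ_i[m]\,V_j[m]-\Gamma(Z_i,Z_j)\big),\qquad\mathbf mZ_n=0,\tag{5.1}$$
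where $D$ is the derivative with respect to $m$. The moments of the right side are $-V_{n-1}+V_{n-1}=0$, so (5.1) is uniquely solvable. Each $Z_n$ is a finite sum of monomials of order $n$.

This is the Chapman–Enskog recursion. It says that $Z[m]=\sum_nZ_n[m]$ formally solves (1.1) when $\partial_tm=\sum_nV_n[m]$. We set $\mathrm{CE}_N=Z_1+\dots+Z_N$.

*Proof of Theorem 4.* In case (a) let $\|\cdot\|=\|\cdot\|_0$ and $j=3/2$. In case (b) let $\|\cdot\|=\|\cdot\|_{-1}$ and $j=1/2$. A monomial of order $n$, evaluated at $m^\varepsilon$, has norm $O(\varepsilon^{n-j})$ and $Y$-norm $O(\varepsilon^n)$.

Solve $\partial_tm=\sum V_n[m]$, $m(0)=m^\varepsilon$, as a formal Taylor series in $t$, and substitute the result in $Z$. Each time derivative raises the order by at least one. So the part of $Z[m(t)]$ of any given order is a polynomial in $t$.

Let $f^a(t)$ be the sum of the parts of order at most $N+1$. Then $f^a(0)=\mathrm{CE}_{N+1}[m^\varepsilon]$. The residual
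$$r=\partial_tf^a-Bf^a-\Gamma(f^a,f^a)$$
is a finite sum of monomials of order at least $N+2$, with coefficients polynomial in $t$.

Take $T=|\log\varepsilon|^2$. On $[-T,0]$ we have $\|f^a\|_Y=O(\varepsilon)$ and $\|r\|=O(\varepsilon^{N+2-j}T^{C_N})$. Let $f$ be the exact solution with $f(-T)=f^a(-T)$.

* In case (a), its rescaled datum is $Z_1[\tilde m]+o(1)$ in $X_0$. By Lemma 2.2 and (3.5), $f$ is admissible for small $\varepsilon$, and $\|f\|_Y=O(\varepsilon)$.
* In case (b), its datum has norm $O(\varepsilon^{1/2})$. By (4.2), $\|f\|_Y=O(\varepsilon^{1/2})$.

In both cases (2.4) and (2.1) give
$$\sup_{[-T,0]}\|f-f^a\|\le CT\varepsilon^{1/2}\sup_{[-T,0]}\|f-f^a\|+CT\sup_{[-T,0]}\|r\|.$$
Hence $\|f(0)-\mathrm{CE}_N[m^\varepsilon]\|=O(\varepsilon^{N+1-j})$.

By Theorem 1(c) or Theorem 3, the distance from $f(0)$ to $\mathcal G$ or $\mathcal M$, respectively, is at most $Ce^{-\gamma(T-C|\log\varepsilon|)}$. This is smaller than every power of $\varepsilon$, which proves (a).

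In case (b) we have found $g\in\mathcal M$ within $O(\varepsilon^{N+1/2})$ of $\mathrm{CE}_N[m^\varepsilon]$. Now $g=G(\chi\mathbf mg)$, the moments of $\mathrm{CE}_N[m^\varepsilon]$ are $m^\varepsilon$, and $G$ is Lipschitz. This gives (b). ∎

## 6. Proof of Theorem 5

Let $k$ be large. Suppose $f_0\in\mathcal C$ has $0<a:=\|f_0\|_0\le\eta$ and $\widehat{\mathbf mf_0}=0$ on $\{|\xi|<k\}$. We show that $k$ is bounded in terms of $\ell$.

Let $f$ be the solution with datum $f_0$, and let $f^\circ(t,x,v)=f_0(x-tv,v)$ be the free flow. By Lemma 2.2, $\|f(t)\|_0\le Ca$. Hence
$$\|f(t)-f^\circ(t)\|_{L^2_vH_0}\le Cta.$$
Also $\|f^\circ(t)\|_{L^2_vH_0}=\|f_0\|_{L^2_vH_0}\ge a/\ell$. So there is $\tau=\tau(\ell)>0$ such that $\|f(t)\|_0\ge ca/\ell$ for $t\le\tau$. Since $f(t)\in\mathcal C$, this gives $\|\mathbf mf(t)\|_{H_0}\ge ca/\ell^2$. After decreasing $\tau$,
$$\|\mathbf mf^\circ(t)\|_{H_0}\ge\frac{ca}{2\ell^2}\qquad(0\le t\le\tau).\tag{6.1}$$

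We now use velocity averaging, as in [GLPS]. The Fourier transform $n(t,\xi)$ of $\mathbf mf^\circ$ has components $\int e^{-itv\cdot\xi}\hat f_0(\xi,v)e_i(v)\,dv$. Put $\psi(\xi)=\|\hat f_0(\xi,\cdot)\|_{L^2_v}$. Plancherel's theorem in the component of $v$ along $\xi$, and the Cauchy–Schwarz inequality in the other two components, give
$$\int_{\mathbb R}|n(t,\xi)|^2\,dt\le C|\xi|^{-1}\psi(\xi)^2.$$
We claim that, for almost every $\xi$,
$$\int_{1/k}^\infty|n(t,\xi)|^2\,\frac{dt}t\le C\psi(\xi)^2.\tag{6.2}$$
For $|\xi|\ge k$ this is immediate. For $|\xi|<k$ we have $n(0,\xi)=0$, so $|n(t,\xi)|\le Ct|\xi|\psi(\xi)$. Use this bound for $t\le1/|\xi|$ and the averaging bound for $t\ge1/|\xi|$.

Multiply (6.2) by $\omega_0^2$, integrate in $\xi$, and compare with (6.1). The result is $\log(k\tau)\le C\ell^4$, which bounds $k$ in terms of $\ell$. ∎
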